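\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thrmx}{Theorem}
\renewcommand{\thethrmx}{\Alph{thrmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{exmple}[lem]{Example}
\newtheorem{rmk}[lem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\title{A Calabi-Yau theorem for Hodge-Riemann forms and mixed Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Theta$ be a closed $(n-2,n-2)$-form on a compact complex manifold which satisfies the Hodge index theorem at every point. We prove that the equation $(\alpha+dd^cu)^2\wedge\Theta=\Phi$ has a smooth solution for every admissible $\alpha$ and every volume form $\Phi$ of the right total mass. This settles the quadratic case of Xiao's conjecture on mixed Hessian equations in all dimensions, and the whole conjecture in dimension at most four. The main step replaces the pointwise third order inequality of Aubin and Yau by a Frobenius theorem for concentrating measures.
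\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mixed Hessian equations}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and write $dd^c=i\partial\bar\partial$. Xiao \cite{Xia} proved a Hodge index theorem for products of $m$-positive classes. He asked whether it comes from a nonlinear equation, in the way that the classical theorem comes from Yau's theorem. For closed $m$-positive forms $\alpha,\alpha_1,\dots,\alpha_{m-l}$ and a volume form $\Phi$ of the right mass, he predicted in \cite[Section 3.4.2]{Xia} the solvability of
\begin{equation}\label{eq xiao}
(\alpha+dd^cu)^l\wedge\alpha_1\wedge\dots\wedge\alpha_{m-l}\wedge\omega^{n-m}=\Phi .
\end{equation}

Much of the program in \cite{Xia} has since been carried out. Fu, Li, Zhang and Zhang \cite{FLZZ} characterized the $m$-positive cone numerically, and E.~Li \cite{Li} proved the Hodge-Riemann relations in all bidegrees. Equation \eqref{eq xiao} has remained open. It appears, for the larger class of sequentially positive coefficients, as \cite[Conjecture 1.5]{Li}. The known cases recorded there are the linear equation and the ordinary Hessian equation, whose coefficient is a power of one K\"ahler form \cite{Yau,HMW,DK,Sze}.

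The second order estimates in those works use that the operator is a symmetric function of the eigenvalues with respect to one metric. This structure is in general lost as soon as there are two different coefficient forms. The first example is $(\alpha+dd^cu)^2\wedge\omega_1\wedge\omega_2=\Phi$ on a fourfold.

\subsection{The main result}
We solve the quadratic equation assuming only the pointwise Hodge index theorem. A smooth real $(n-2,n-2)$-form $\Theta$ will be called a \emph{Hodge-Riemann form} if, at every point, the quadratic form $\beta\mapsto\beta^2\wedge\Theta$ on real $(1,1)$-forms has signature $(1,n^2-1)$. The set $\{\beta^2\wedge\Theta>0\}$ then consists of two opposite convex cones. The forms $i\xi\wedge\bar\xi$, $\xi\neq0$, are null and form a connected set, so they lie on the boundary of one of these cones. We denote that cone by $\Gamma$. A form with values in $\Gamma$ is called \emph{admissible}.

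\begin{thrmx}\label{thrm A}
Let $X$ be a compact connected complex manifold of dimension $n\geq2$, and let $\Theta$ be a closed Hodge-Riemann form on $X$. Let $\alpha$ be a smooth admissible $(1,1)$-form with $d(\alpha\wedge\Theta)=0$. Then for every smooth volume form $\Phi>0$ with $\int_X\Phi=\int_X\alpha^2\wedge\Theta$, the equation
\begin{equation}\label{eq main}
(\alpha+dd^cu)^2\wedge\Theta=\Phi
\end{equation}
has a smooth solution $u$. It is unique up to a constant, and $\alpha+dd^cu$ is admissible.
\end{thrmx}

The manifold need not be K\"ahler, and $\Theta$ need not be a product. For $n=2$ and $\Theta=1$ we recover Yau's theorem on surfaces.

\begin{thrmx}\label{thrm B}
Equation \eqref{eq xiao} has a smooth solution, unique up to a constant, when $l=2$, for all $2\leq m\leq n$. The same holds for every $l$ when $n\leq4$. Likewise, Conjecture 1.5 of \cite{Li} holds for equations of degree two in all dimensions, and for equations of any degree in dimension at most four.
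\end{thrmx}

The cases $3\leq l\leq n-2$ are not settled here; see Section \ref{sec misc}.

\begin{exmple}
Theorem \ref{thrm A} applies to $\Theta=\omega_1\wedge\dots\wedge\omega_{n-2}$ for arbitrary K\"ahler forms $\omega_k$. By Ross and Toma \cite{RT}, it also applies to every nonzero Schur polynomial of degree $n-2$ in K\"ahler forms.
\end{exmple}

\begin{rmk}
In \cite{Xia} the positivity of the solution is phrased with respect to $\omega$. Every admissible form $\alpha+dd^cu$ is the unique solution for its own volume form. So admissibility is all that can be required in general, and this is the formulation of \cite{Li}.
\end{rmk}

Here is the idea of the proof. Where $W=\alpha+dd^cu$ is large, it is close to a form of rank one, whose kernel is a field of complex hyperplanes. The computation of Aubin and Yau goes through up to a term which is linear in the Levi form of this field and has no sign. We do not estimate this term pointwise. We show instead that the region where $W$ is nearly largest is thinner than a real hypersurface, and that on such a region the Levi form averages to zero.

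Section \ref{sec prel} contains the linear algebra, the estimates of order zero and the Frobenius theorem. The Laplacian estimate and the main results are proved in Section \ref{sec main}.

\section{Preliminaries}\label{sec prel}

\subsection{Lorentzian forms and a regularized equation}\label{sec lorentz}
Put $dV=\alpha^2\wedge\Theta$, and scale $\Theta$ and $\Phi$ so that $\int dV=1$. We write $|E|$ for the volume of a set $E$. Let
\[
Q(\beta,\gamma)=\frac{\beta\wedge\gamma\wedge\Theta}{dV},\qquad \tr\beta=Q(\beta,\alpha).
\]
Since $\alpha\in\Gamma$, the formula $|\xi|^2=\tr(i\xi\wedge\bar\xi)$ defines a Hermitian metric, whose trace is $\tr$. On $(1,1)$-forms we use the norm $|\beta|^2=2|\tr\beta|^2-Q(\beta,\bar\beta)$. For real forms of trace one,
\begin{equation}\label{eq polar}
2Q(\beta,\gamma)=|\beta-\gamma|^2+Q(\beta,\beta)+Q(\gamma,\gamma).
\end{equation}
For $0\leq\eps\leq1$, the form $Q_\eps(\beta,\gamma)=Q(\beta,\gamma)+\eps^2\tr\beta\tr\gamma$ is again Lorentzian. Its positive cone contains $\Gamma$, and on that cone the reverse Cauchy-Schwarz inequality holds.

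Throughout, $f$ is one of the functions $1-t+t\Phi/dV$, $0\leq t\leq1$. The constants $C,c>0$ depend only on $X,\Theta,\alpha,\Phi$. For a smooth function $v$ we write
\[
W=\alpha+dd^cv,\qquad\lambda=\tr W,\qquad M=\sup\lambda .
\]
By Stokes' theorem, $\int\lambda\,dV=\int Q(W,W)\,dV=1$. We call $v$ an \emph{$\eps$-solution} for $f$ if $\lambda>0$, $\eps^2M\leq1$, and
\begin{equation}\label{eq reg}
Q_\eps(W,W)=f+b
\end{equation}
for some constant $b$. Integration gives $0\leq b\leq\eps^2M$. Thus the $0$-solutions are the admissible solutions of $W^2\wedge\Theta=f\,dV$. Every $\eps$-solution satisfies $\lambda\geq c$ and $|W|\leq C\lambda$.

To an $\eps$-solution we attach
\[
P=W/\lambda,\quad\delta=|P\wedge P|,\quad Lh=Q_\eps(P,dd^ch),\quad|\xi|_P^2=Q_\eps(P,i\xi\wedge\bar\xi).
\]
Let $\Pi_\xi=i\xi\wedge\bar\xi/|\xi|^2$. By \eqref{eq polar},
\begin{equation}\label{eq symbol}
2|\xi|_P^2=|\xi|^2\left(|P-\Pi_\xi|^2+(f+b)\lambda^{-2}+\eps^2\right).
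\end{equation}
Since $\xi\wedge\Pi_\xi=0$ and $\Pi_\xi\wedge\Pi_\xi=0$, this gives
\begin{equation}\label{eq control}
|\xi\wedge P|+(\delta+\eps+\lambda^{-1})|\xi|\leq C|\xi|_P,\qquad|\xi|_P\leq C|\xi|.
\end{equation}
The coefficients of $P\wedge P$ are multiples of the $2\times2$ minors of $P$. Taking a Schur complement shows that $|P-\Pi_\xi|\leq C\delta$ for some $\xi$. We also have
\begin{equation}\label{eq Lv}
Lv=(f+b)\lambda^{-1}-1-\eps^2.
\end{equation}
As $W\wedge\Theta$ and $\alpha\wedge\Theta$ are closed, for Lipschitz $\rho$ we have
\begin{equation}\label{eq parts}
\int\rho\,Lh\;\lambda\,dV=-\operatorname{Re}\int\left(\langle\partial\rho,\partial h\rangle_P+\eps^2\rho\,\langle\partial\log\lambda,\partial h\rangle\right)\lambda\,dV.
\end{equation}

Two standard facts will be used.

\emph{Openness.} The linearization of \eqref{eq reg} in $(v,b)$ is $(\dot v,\dot b)\mapsto2\lambda L\dot v-\dot b$. By the maximum principle and the Fredholm alternative, it is invertible when $\dot v$ is taken modulo constants. So solutions of \eqref{eq reg} persist under small changes of $\eps$ and $f$.

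\emph{Closedness.} Bounds on $\osc v$ and $M$ imply bounds on all derivatives of $v$. Indeed, \eqref{eq reg} reads
\[
\sqrt{1+\eps^2}\,\tr W-\sqrt{f+b+|W-(\tr W)\alpha|^2}=0 .
\]
The left side is smooth, concave in $W$, and uniformly elliptic on bounded sets of Hermitian matrices. For such equations, bounds on $v$ and $dd^cv$ imply a H\"older bound on the second derivatives, by the form of the Evans-Krylov theorem in \cite{TWWY}. Schauder theory does the rest.

\subsection{Estimates of order zero}
We use the Alexandrov-Bakelman-Pucci method, as in \cite{Blo,Sze}.

\begin{lem}\label{lem abp}
Let $L$ be the operator of an $\eps$-solution, and let $0<\sigma\leq1$. If a smooth function $h$ satisfies $\lambda Lh\geq\sigma\lambda-C$, then $|\{h\geq\sup h-\sigma\}|\geq c\sigma^{2n}$.
\end{lem}

\begin{proof}
Consider the Hermitian form $\lambda|\xi|_P^2$. If $\xi\perp\xi'$, then $\Pi_\xi$ and $\Pi_{\xi'}$ cannot both be close to $P$. So by \eqref{eq symbol}, all its eigenvalues but one are at least $c\lambda$, and the last is at least $c/\lambda$. Its determinant is therefore at least $c$.

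In a unit coordinate ball centered at a maximum point of $h$, put $h'=h-c_1\sigma|z|^2$. Here $c_1\leq 1$ is so small that $\lambda Lh'\geq-C$. Let $E$ be the set where $h'$ has an upper supporting plane of slope at most $c_1\sigma/2$. Every such slope occurs, so $\int_E\det(-D^2h')\geq c\sigma^{2n}$. On $E$ we have $h\geq\sup h-\sigma$ and $D^2h'\leq0$. The arithmetic-geometric mean inequality gives $\det(-h'_{p\bar q})\leq C$ there. Finally $\det(-D^2h')\leq C\det(-h'_{p\bar q})^2$ on $E$, so $|E|\geq c\sigma^{2n}$.
\end{proof}

\begin{lem}\label{lem zero}
\begin{enumerate}
\item Every $\eps$-solution satisfies $\osc v\leq C$.
\item The $0$-solutions with supremum zero form a precompact subset of $C^0(X)$.
\item Let $u$ be a $0$-solution and $v$ an $\eps$-solution for the same $f$, with $\eps>0$. Then $\osc(v-u)\leq C\eps^2M$, where $M$ refers to $v$.
\end{enumerate}
\end{lem}

\begin{proof}
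Normalize all solutions to have supremum zero.

(1) Since $\tr dd^cv>-1$, Green's formula shows that the functions $v$ lie in a compact subset of $L^1$. By \eqref{eq Lv}, Lemma \ref{lem abp} applies to $h=-v$ with $\sigma=1$. This bounds $\inf v$.

(2) Let $u,u'$ be $0$-solutions, possibly for different $f$. For the operator of $u$, the function $h=(1-\sigma)u'-u$ satisfies $\lambda Lh\geq\sigma\lambda-C$. Hence
\[
\sup(u'-u)\leq C\sigma+C\sigma^{-2n}\|u'-u\|_{L^1}.
\]
So a sequence which is Cauchy in $L^1$ is Cauchy in $C^0$.

(3) The argument is related to the mean value inequality of \cite{GPS}. Put $t=\eps^2M$ and $w=(v-u-\inf(v-u))/t$. The reverse Cauchy-Schwarz inequality gives $Q_\eps(W_v,W_u)\geq f$, so $\lambda_vL_v(-w)\geq-b/t\geq-1$. By Lemma \ref{lem abp} for $h=-w-v$, we have $w\leq C$ on a set of volume at least $c$. Thus $w'=w-u-C$ is nonpositive on that set, for a suitable $C$.

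Next, $Q(W_v+t\alpha,W_v+t\alpha)\geq f+b-\eps^2\lambda_v^2+2t\lambda_v\geq f$. So $Q(W_u,W_v+t\alpha)\geq f$, and
\[
\lambda_uL_uw'=t^{-1}\left(Q(W_u,W_v+t\alpha)-(1+t)f\right)\geq-f.
\]
By \eqref{eq parts} and \eqref{eq control}, $\int|\nabla w'_+|^2\lambda_u^{-1}dV\leq C\int w'_+dV$. Since $\int\lambda_udV=1$, the Poincar\'e and Cauchy-Schwarz inequalities give
\[
\int w'_+dV\leq C\int|\nabla w'_+|\,dV\leq C\Big(\int w'_+dV\Big)^{1/2}.
\]
So $\int w'_+dV\leq C$. Lemma \ref{lem abp}, for $L_u$ and $h=w'-u$, now bounds $\sup w'$.
\end{proof}

\subsection{A Frobenius theorem for concentrating measures}
Write points of $\R^{2n}$ as $x=(s_1,\dots,s_{2n-2},y_1,y_2)$. Let $\pi:\R^{2n}\to\R^{2n-1}$ forget $y_2$. Consider vector fields
\[
Y_k=\partial_{s_k}+a_k\partial_{y_1}+a_k'\partial_{y_2},\qquad1\leq k\leq2n-2,
\]
and put $\mathbf a=(a_k,a_k')_k$. Let $\kappa=Y_1a_2-Y_2a_1$ be the $y_1$-component of $[Y_1,Y_2]$. The next result says that $\kappa$ has small mean for any density which is regular along the $Y_k$ and has a small projection.

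\begin{prop}\label{prop frob}
For $C_0\geq1$ and $0<\eta<1$ there is $v_0>0$ with the following property. Let $g$ be Lipschitz with compact support, let $\mathbf a$ be smooth with $|\mathbf a|\leq C_0$ near that support, and let $I\geq1$. Assume that
\[
\int g^2(1+|\nabla\mathbf a|^2)\leq C_0,\qquad\sum_k\int|Y_kg|^2\leq C_0I.
\]
Assume also that a Borel set $G\subset\R^{2n-1}$ satisfies $I^n|G|\leq v_0$ and $\int_{\pi x\notin G}g^2\leq\eta^2$. Then $\left|\int\kappa g^2\right|\leq C(n,C_0)\,\eta$.
\end{prop}

Frobenius theorems for a fixed normal current are proved in \cite{AMS}, and projections are used for dimension bounds in \cite{ADHR}. The heat flow is the tool in Gennaioli and Rindler's proof of the vanishing mass conjecture \cite{GR}, to which Step 1 below is closely related. We need rough vector fields and a polynomial dependence on $I$, so we give a complete proof.

\begin{proof}
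In this proof $C$ depends only on $n$ and $C_0$.

\emph{Step 1.} Put $\mathcal E=\int g^2(1+|\nabla\mathbf a|^2)+\sum_k\int|Y_kg|^2$. Assuming only $|\mathbf a|\leq C_0$ and $|G|\leq v_0$, we prove
\begin{equation}\label{eq unit}
\Big|\int\kappa g^2\Big|\leq C\eta\,\mathcal E+C\mathcal E^{1/2}\Big(\int_{\pi x\notin G}g^2\Big)^{1/2}.
\end{equation}
By homogeneity let $\int g^2=1$. The left side is at most $C\mathcal E^{1/2}$, so we may assume $\mathcal E\leq\eta^{-2}$.

Let $x$ be a random point with density $g^2$, and let $B_t$ be an independent Brownian motion in $\R^{2n-1}$. Put $Z_t=\pi x+B_t$ for $0\leq t\leq1$. Let $p_t$ be the density of $Z_t$, and $S=\nabla\log p_t$. For square integrable $h(x)$ put
\[
\bar h(t,z)=\E[h(x)\mid Z_t=z].
\]
Then $p_t\bar h$ is the heat evolution of $\pi_*(hg^2)$. We write $\Var$ and $\Cov$ for the corresponding conditional variance and covariance, and we evaluate all these functions at $(t,Z_t)$.

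As $t$ decreases from $1$ to $0$, the process $Z_t$ is a Brownian motion with drift $S$ (see \cite{Fol}), and $\bar h$ is a continuous martingale. It\^o's formula gives
\begin{equation}\label{eq ito}
\E\int_0^1|\nabla\bar h|^2dt\leq\E h^2,\qquad\log\frac{p_t(Z_t)}{p_1(Z_1)}=\frac12\int_t^1|S|^2+\mathcal M_t,
\end{equation}
where $\mathcal M_t$ is a martingale with quadratic variation $\int_t^1|S|^2$.

Suppose that a vector field $V$ satisfies $\dv(g^2V)=g^2d$. Pushing forward and applying the heat flow gives $S\cdot\overline{\pi V}=\bar d-\dv\overline{\pi V}$. Hence
\begin{equation}\label{eq score}
\E\int_0^1|S\cdot\overline{\pi V}|^2dt\leq C\,\E(|V|^2+d^2).
\end{equation}
Define $d_k$ by $\dv(g^2Y_k)=g^2d_k$, so that $\E d_k^2\leq C\mathcal E$. We apply \eqref{eq score} to the fields $Y_k$, to $a_kY_k$, and to
\[
D=[Y_1,Y_2]+d_1Y_2-d_2Y_1 .
\]
Here $\dv(g^2D)=0$, because $\int g^2d_1Y_2h=-\int g^2Y_1Y_2h$ for every test function $h$, and likewise with $1$ and $2$ exchanged. In all three cases the right side of \eqref{eq score} is at most $C\mathcal E$.

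Write $S=(S_1,\dots,S_{2n-2},S_y)$ and $R_k=S\cdot\overline{\pi Y_k}=S_k+\bar a_kS_y$. Then
\begin{align*}
S\cdot\overline{\pi(a_kY_k)}&=\bar a_kR_k+\Var(a_k)\,S_y,\\
S\cdot\overline{\pi D}&=\bar d_1R_2-\bar d_2R_1+\left(\bar\kappa+\Cov(d_1,a_2)-\Cov(d_2,a_1)\right)S_y.
\end{align*}
Put
\[
\Delta=\Var(a_1)+\Var(a_2)+|\bar\kappa+\Cov(d_1,a_2)-\Cov(d_2,a_1)|.
\]
Let $\mathcal N$ be the event that $\Delta>\eta^2$ for all $t\in(0,1]$. On $\mathcal N$ the formulas above give
\[
|S|\leq C\eta^{-2}(1+|\bar d_1|+|\bar d_2|)R,\qquad\text{where }\ \E\int_0^1R^2dt\leq C\mathcal E .
\]
By the inequalities of Doob and Markov, $\int_0^1|S|^2\leq\Lambda_1$ on $\mathcal N$, outside an event of probability $\eta^2$. Here $\Lambda_1$ depends only on $n,C_0,\eta$.

Now apply Doob's inequality to $\mathcal M$, stopped when its quadratic variation exceeds $\Lambda_1$. Note that $p_1\leq1$, and that $p_t\to p_0$ uniformly as $t\to0$. By \eqref{eq ito}, $p_0(Z_0)\leq\Lambda=\Lambda(n,C_0,\eta)$ on $\mathcal N$, outside an event of probability $2\eta^2$. With $v_0=\eta^2/\Lambda$ we get
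\[
\mathbb P(\mathcal N)\leq2\eta^2+\Lambda|G|+\mathbb P(Z_0\notin G)\leq3\eta^2+\mathbb P(Z_0\notin G).
\]
Off $\mathcal N$, stop at the largest $t$ with $\Delta\leq\eta^2$. At that time
\[
|\bar\kappa|\leq\eta^2+C\eta\,\big(\overline{d_1^2+d_2^2}\big)^{1/2}.
\]
Optional stopping gives $|\E\,\kappa1_{\mathcal N^c}|\leq C\eta\,\mathcal E^{1/2}$. Also $|\E\,\kappa1_{\mathcal N}|\leq C(\mathcal E\,\mathbb P(\mathcal N))^{1/2}$. This proves \eqref{eq unit}.

\emph{Step 2.} Put $\sigma=I^{-1/2}$. Fix a smooth compactly supported $\chi$ with $\sum_\nu\chi(\cdot-\nu)^2=1$, where $\nu=(\nu_k)\in(\mathbb Z^2)^{2n-2}$. Let $g_\nu=g\,\chi(\mathbf a/\sigma-\nu)$. For each $\nu$ with $g_\nu\not\equiv0$, use the coordinates
\[
s=\sigma\hat s,\qquad y=\sigma^2\Big(\hat y+\sum_k\hat s_k\nu_k\Big).
\]
In these coordinates the fields $\hat Y_k=\sigma Y_k$ have the same form as before, with coefficients $\hat{\mathbf a}=\mathbf a/\sigma-\nu$. On the support of $g_\nu$,
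\[
|\hat{\mathbf a}|\leq C,\quad\hat\kappa=\kappa,\quad|\hat\nabla\hat{\mathbf a}|\leq C|\nabla\mathbf a|,\quad|\hat Y_kg_\nu|\leq\sigma|Y_kg|+C|g||\nabla\mathbf a|.
\]
The fibers of $\pi$ are unchanged, and $G$ becomes a set of measure $I^n|G|$. Apply \eqref{eq unit} to each $g_\nu$; the constant Jacobian cancels from the two sides. The supports have bounded overlap, so the energies of the $g_\nu$ add up to at most $C$. Summing over $\nu$ and using the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\section{The quadratic mixed Hessian equation}\label{sec main}

\subsection{A differential inequality}
For an $\eps$-solution put $\ell=\partial\log\lambda$ and $T=\nabla^{1,0}P$, where $\nabla$ is the Chern connection. In a unitary frame, $T$ consists of $n$ traceless complex $(1,1)$-forms $T_k=\nabla_kP$, and $|T|^2=-\sum_kQ(T_k,\overline{T_k})$. The identity $\partial W=\partial\alpha$ gives
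\begin{equation}\label{eq closed}
\ell\wedge P+\sum_kdz_k\wedge T_k=O(1).
\end{equation}

\begin{lem}\label{lem diff}
$L\log\lambda\geq|T|^2-|\ell|_P^2-C(1+|T|+|\ell|_P)$.
\end{lem}

\begin{proof}
Take a chart from a fixed finite atlas, changed linearly so that the metric is standard at the given point. Write
\[
H_k=\lambda^{-1}\partial_kW=\ell_k'P+T_k',\qquad\tr T_k'=0 .
\]
Then $\ell'=\ell+O(1)$ and $T'=T+O(1)$. We have $\partial_p\partial_{\bar q}W_{k\bar k}=\partial_k\partial_{\bar k}W_{p\bar q}+O(1)$. The terms of $L\lambda$ in which exactly one derivative falls on the metric are bounded by $C\sum_{p,q}|\partial W_{p\bar q}|_P$. Hence
\[
\lambda^{-1}L\lambda=\lambda^{-2}\sum_kQ_\eps(W,\partial_k\partial_{\bar k}W)+O(1+|T|+|\ell|_P).
\]
Differentiating the coefficients of $Q_\eps(\beta,\gamma)$ produces a term $O(|\beta\wedge\gamma|+\eps^2|\beta||\gamma|)$. By \eqref{eq control},
\[
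|P\wedge H_k|+\eps^2|H_k|\leq C(1+|T|+|\ell|_P).
\]
So differentiating \eqref{eq reg} once and twice gives
\begin{align*}
Q_\eps(P,H_k)&=O(\delta+\eps^2+\lambda^{-2}),\\
\lambda^{-2}Q_\eps(W,\partial_k\partial_{\bar k}W)&=-Q_\eps(H_k,\overline{H_k})+O(1+|T|+|\ell|_P).
\end{align*}
Finally,
\[
-Q_\eps(H_k,\overline{H_k})=|T_k'|^2+|\ell_k'|^2Q_\eps(P,P)-2\operatorname{Re}\big(\overline{\ell_k'}\,Q_\eps(P,H_k)\big).
\]
The second term is nonnegative, and the third is $O(1+|\ell|_P)$ by \eqref{eq control}. Since $L\log\lambda=\lambda^{-1}L\lambda-|\ell|_P^2$, the lemma follows.
\end{proof}

One would now like to have $|T|\geq|\ell|_P$, up to lower order terms. At a point where $P$ has rank one, \eqref{eq closed} gives this only with a constant factor. We shall recover the factor $1$ after averaging.

\subsection{The Laplacian estimate}

\begin{prop}\label{prop lap}
\begin{enumerate}
\item[(a)] There is $K\geq1$ with the following property. If $f$ admits a $0$-solution, then no $\eps$-solution for $f$ with $0<\eps\leq K^{-2}$ satisfies $\eps M=K$.
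\item[(b)] Every $0$-solution satisfies $M\leq C$.
\end{enumerate}
\end{prop}

Both parts are proved by one argument. In part (b) it uses the following consequence of part (a). In a chart, let $h_r$ denote the convolution of $h$ at scale $r$ with a fixed smooth radial kernel, which is positive exactly on the open unit ball.

\begin{lem}\label{lem zyg}
Assume Proposition \ref{prop lap}(a). On a fixed compact subset of a chart, every $0$-solution $u$ satisfies $|u_r-u|\leq Cr$ and $\lambda_r\leq C/r$ for $0<r<c$.
\end{lem}

\begin{proof}
Consider the set of $\eps\in(0,K^{-2}]$ for which $f$ has an $\eps$-solution with $\eps M\leq K$. By openness at $u$, it contains all small $\eps$. It is closed, by Lemma \ref{lem zero}(1) and closedness. It is open, by (a) and openness. So it is the whole interval.

Take $\eps=r$. By Lemma \ref{lem zero}(3), there is $v$ with $|v-u|\leq Cr$ and $|dd^cv|\leq C/r$. The bound on its Euclidean Laplacian gives $|v_r-v|\leq Cr$, so $|u_r-u|\leq Cr$. Moreover,
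\[
|dd^cu_r|\leq|dd^cv_r|+Cr^{-2}\sup|u-v|\leq C/r .
\]
Since $\lambda_r=\tr W_r+O(r\lambda_r)$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop lap}]
Suppose that (a) fails, or that (a) holds and (b) fails. We get a sequence of $\eps$-solutions $v$ with $M\to\infty$, and we suppress its index. In case (a), $\eps M\to\infty$ and $\eps^2M\to0$. In case (b), $\eps=0$. Normalize $\sup v=0$. By Lemma \ref{lem zero} we may assume that $v$ converges uniformly, and that the limit is a uniform limit of $0$-solutions.

Let $A\geq1$ be large and $\tau\in(0,1)$ be small; they are chosen in Step 5. Fix a $0$-solution $\tilde u$ such that $w=\tilde u-v$ satisfies $0\leq w\leq\tau$ far enough along the sequence. Constants $C_A,c_A$ may depend on $A$, but not on $\tau$ or $\tilde u$. Constants $C',c'$ may depend on $A,\tau,\tilde u$ and on fixed cutoff functions. No constant depends on the index.

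\medskip
\emph{Step 1: an integral inequality.} Put
\[
\psi=e^{-Av},\qquad H=\log\lambda+\psi+\frac{w^2}\tau,\qquad\theta=A\psi\,\partial\tilde u,\qquad J^2=|\partial H|_P^2+|\partial w|_P^2 .
\]
Then $1\leq\psi\leq C_A$ and
\begin{equation}\label{eq theta}
|\ell-\theta|_P+|\partial\psi+\theta|_P\leq C_AJ.
\end{equation}
We work on the set $\{H>\sup H-\tau\}$, where $\lambda\geq c_AM\to\infty$. We have $Lw\geq-C/\lambda$, because $\alpha+dd^c\tilde u$ is admissible. Together with \eqref{eq Lv}, this gives
\[
L\psi\geq\frac A2\psi+\frac{|\partial\psi|_P^2}\psi,\qquad L\frac{w^2}\tau\geq\frac2\tau|\partial w|_P^2-1 .
\]
By Lemma \ref{lem diff}, \eqref{eq theta} and Young's inequality,
\[
LH-2|\ell|_P|\partial H|_P\geq\mathcal R+\frac2\tau|\partial w|_P^2-C_AJ^2,
\]
where
\[
\mathcal R=(|T|-C)_+^2-\Big(1-\frac1{2\psi}\Big)|\theta|_P^2-C|\theta|_P+\frac A2\psi-C .
\]
Let $\sup H-\tau\leq s<\sup H$ and $d\in\{1,2\}$. Apply \eqref{eq parts} with $\rho=(H-s)_+^d$, noting that $\eps^2|\xi|^2\leq2|\xi|_P^2$ and $H-s\leq\tau$. For $\tau\leq c_A$ we obtain
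\begin{equation}\label{eq int}
\frac12\int_{H>s}(H-s)^{d-1}|\partial H|_P^2\,\lambda\,dV+\int(H-s)_+^d\Big(\mathcal R+\frac{J^2}{4\tau}\Big)\lambda\,dV\leq0.
\end{equation}

\medskip
\emph{Step 2: a probability measure.} Let $U(s)=\int(H-s)_+^2\lambda\,dV$. This is a $C^1$ function, at most $1$ on our interval, and zero at $s=\sup H$. Put $\gamma=1/(10n)$. By the mean value theorem for $U^\gamma$, we can choose $s$ so that
\[
|U'(s)|\leq C'IU,\qquad\text{where }U=U(s)\text{ and }I=U^{-\gamma}\geq1 .
\]
Pass to a subsequence along which $U$ converges. Define
\[
g=(H-s)_+\sqrt{\lambda/U},\qquad d\mu=g^2dV .
\]
Then $\mu$ is a probability measure. Since $|\theta|\leq C'$, the cases $d=2$ and $d=1$ of \eqref{eq int} give
\begin{equation}\label{eq energy}
\int(|T|^2+|\ell|_P^2)\,d\mu\leq C',\qquad\int|\partial g|_P^2\,dV\leq C'I.
\end{equation}
For $\eta>0$ let $E_\eta=\{H\geq s+\eta/I\}$. By the choice of $s$ and Chebyshev's inequality,
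\begin{equation}\label{eq vol}
\mu(X\setminus E_\eta)\leq C'\eta,\qquad|E_\eta|\leq\frac{C'I^2U}{\eta^2M}.
\end{equation}
By \eqref{eq control} and \eqref{eq energy}, the function $\delta g$ has squared $W^{1,2}$ norm at most $C'I$. The Sobolev inequality then gives
\[
\int\delta^2d\mu\leq C'\big(\eta+I|E_\eta|^{1/n}\big).
\]
Take $\eta=(U/M)^{1/4}$. By the choice of $\gamma$,
\begin{equation}\label{eq rank}
I\int\delta^2d\mu\leq C'M^{-1/(2n)}\longrightarrow0 .
\end{equation}

\medskip
\emph{Step 3: the measure has small projections.} Take a chart. Let $\phi$ be a smooth function of $(x,P)$, with compact support in the region where $x$ is in the chart and $P_{1\bar1}>0$. Put $\tilde g=\phi(x,P(x))\,g$. Let $\pi$ forget either $\operatorname{Re}z_1$ or $\operatorname{Im}z_1$. We claim that for each $\eta>0$ there are sets $G$ with
\begin{equation}\label{eq thin}
\int_{\pi x\notin G}\tilde g^2\leq C'\eta,\qquad I^n|G|\longrightarrow0 .
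\end{equation}

Suppose first that we are in case (a), or that $U\to0$. Put $r=\eta(\eps+M^{-1})I^{-1/2}$. Let $G$ be the set of fibers of $\pi$ which meet $E_\eta$ in length more than $r$. On any other fiber, the integral of $\tilde g^2$ over $E_\eta$ is at most $r$ times the integral of $|\nabla\tilde g^2|$ over the fiber. By \eqref{eq control} and \eqref{eq energy}, $r\int|\nabla\tilde g^2|\leq C'\eta$. With \eqref{eq vol}, this proves the first half of \eqref{eq thin}. For the second half,
\[
I^n|G|\leq\frac{C'I^n|E_\eta|}r\leq\frac{C'U^{1/2}}{\eta^3(1+\eps M)}\longrightarrow0 .
\]

It remains to treat case (b) with $U\geq c'$, so that $I\leq C'$. Here we show that a large projection would cost a definite amount of $\int\lambda\,dV$ at every scale; compare Mooney's treatment of the real Monge-Amp\`ere equation \cite{Moo}.

Fix a small $r$ and points $x,y$ with $|x-y|\leq r$. We identify forms at $x$ and $y$ by the chart. Choose a semipositive rank one form $\Pi$ with $|P(x)-\Pi|\leq C\delta(x)$ and trace one at $x$. By \eqref{eq symbol} at $y$,
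\[
Q_y(\Pi,W(y))\geq c\,\frac{1+|\Pi\wedge W(y)|^2}{\lambda(y)} .
\]
Replacing $Q_y$ by $Q_x$ changes the left side by at most $Cr|\Pi\wedge W(y)|$. Young's inequality therefore gives
\[
Q_x(P(x),W(y))\geq\frac c{\lambda(y)}-C(r^2+\delta(x))\lambda(y).
\]
By Lemma \ref{lem zyg}, we can add a constant to $v_r-v$ to get a function $h$ with $r\leq h\leq C'r$. Averaging the last inequality over $y$, and using $\lambda_r\leq C'/r$, we get
\begin{equation}\label{eq Lh}
Lh\geq c\,(\lambda^{-1})_r-C'\left(r+\delta/r+\lambda^{-1}\right).
\end{equation}
Let $\chi$ be a cutoff function in the chart, equal to $1$ over the support of $\phi$. Apply \eqref{eq parts} with $\rho=\chi^2g^2/\lambda$, and use \eqref{eq energy}:
\[
\int\chi^2\left(hLh+|\partial h|_P^2\right)d\mu=\frac12\int\chi^2L(h^2)\,d\mu\leq C'r\Big(\int\chi^2|\partial h|_P^2d\mu\Big)^{1/2}.
\]
Thus $\int\chi^2hLh\,d\mu\leq C'r^2$. By \eqref{eq Lh} and \eqref{eq rank},
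\[
\int\chi^2(\lambda^{-1})_r\,d\mu\leq C'r
\]
once the index is large enough, depending on $r$. The constant $C'$ does not depend on $r$.

Let $F_r$ be the set where $\chi=1$ and $(\lambda^{-1})_r\leq r/\eta$. Then $\mu(\{\chi=1\}\setminus F_r)\leq C'\eta$. For $x\in F_r$, at least half of the ball $B(x,r/2)$ lies in $\{\lambda\geq c'\eta/r\}$. Taking a maximal disjoint family of these balls gives
\[
|\pi(F_r)|\leq C'r^{-1}|\{\lambda\geq c'\eta/r\}| .
\]
The sum of the right side over all dyadic $r$ is at most $C'\eta^{-1}\int\lambda\,dV=C'/\eta$. As the index grows, the number of dyadic scales at our disposal tends to infinity. So we can choose $r$ among them with $|\pi(F_r)|\to0$. This proves \eqref{eq thin}.

\medskip
\emph{Step 4: the Levi form averages to zero.} On the support of $\phi$, for $p\geq2$, put
\[
\nu_p=P_{p\bar1}/P_{1\bar1},\qquad X_p=\partial_p-\nu_p\partial_1 .
\]
Regarding $P$ as a Hermitian form, we have $P(X_p,\partial_{\bar1})=0$ and $|P(X_p,\bar X_q)|\leq C'\delta$. Evaluating $\xi\wedge P$ on $X_p,\partial_1,\partial_{\bar1}$ and using \eqref{eq control} gives $|\xi(X_p)|\leq C'|\xi|_P$. Hence \eqref{eq energy} yields
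\[
\int\tilde g^2(1+|\nabla\nu|^2)\leq C',\qquad\int|X_p\tilde g|^2\leq C'I .
\]
By \eqref{eq thin}, Proposition \ref{prop frob} applies to the real fields $X_p+\bar X_p$ and $i(X_p-\bar X_p)$, taken in any order, and to both choices of $\pi$. So the integral against $\tilde g^2$ of every component of every commutator tends to zero. Now
\[
[X_p,\bar X_q]=(\bar X_q\nu_p)\partial_1-(X_p\bar\nu_q)\partial_{\bar1}.
\]
Every test function is a difference of squares of test functions, so $\int\phi\,X_p\bar\nu_q\,d\mu\to0$ for all $\phi$.

Let $X_pP$ denote the derivative of the coefficients of $P$. For $p,q,k\geq2$, the relations $P(\partial_1,\bar X_q)=P(X_k,\partial_{\bar1})=0$ give
\[
(X_pP)(\partial_1,\bar X_q)=P_{1\bar1}X_p\bar\nu_q,\qquad(X_pP)(X_k,\bar X_q)=X_p\big(P(X_k,\bar X_q)\big).
\]
Integrating by parts, the integral of the last expression against $\tilde g^2$ is at most $C'(I\int\delta^2d\mu)^{1/2}$ in absolute value. This tends to zero by \eqref{eq rank}. We conclude that, for all $\phi$,
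\begin{equation}\label{eq weak}
\int\phi\,(X_pP)(\partial_k,\bar X_q)\,d\mu\longrightarrow0\qquad(p,q\geq2,\ 1\leq k\leq n).
\end{equation}

\medskip
\emph{Step 5: passing to the limit.} Put $N=(\ell-\theta)\wedge P$. By \eqref{eq control} and \eqref{eq theta}, $|N|\leq C_AJ$. Push the measures $\mu$, $T\mu$, $N\mu$ forward by $x\mapsto(x,P(x))$. Their supports stay in a compact set. By \eqref{eq energy}, along a subsequence they converge to $\mu^*$, $T^*\mu^*$, $N^*\mu^*$, with $T^*,N^*\in L^2(\mu^*)$.

The functions $\psi$ and $\theta$ converge uniformly, and we keep the same letters for their limits. Also $\eps\to0$, so from now on $|\theta|_P^2=Q(P,i\theta\wedge\bar\theta)$. The expression $\mathcal R$ is convex in $T$. Let $\mathcal R^*$ be its value at $T^*$. By \eqref{eq int} with $d=2$ and lower semicontinuity,
\begin{equation}\label{eq limit}
\int\Big(\mathcal R^*+\frac{c_A}\tau|N^*|^2\Big)d\mu^*\leq0 .
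\end{equation}

By \eqref{eq rank}, at $\mu^*$-almost every point we have $P=i\,dz_1\wedge d\bar z_1$ in some unitary coframe. The fields $X_p$ of Step 4 span the kernel of $P$. The regions of Step 4 cover the support of $\mu^*$, if we use a fixed finite atlas and permute coordinates. In these charts $T$ differs from the coordinate derivative of $P$ by at most $C$. So \eqref{eq weak} shows that the components of $T^*_p$ satisfy
\[
T^*_{p,k\bar q}=O(1)\qquad(p,q\geq2,\ 1\leq k\leq n).
\]
Here and below the implied constants do not depend on $A$ or $\tau$. Since $T^*_p$ is traceless, also $T^*_{p,1\bar1}=O(1)$ for $p\geq2$.

The limit of \eqref{eq closed} is $\theta\wedge P+N^*+\sum_kdz_k\wedge T_k^*=O(1)$. Its coefficients of $dz_1\wedge dz_p\wedge d\bar z_1$ and $dz_1\wedge dz_p\wedge d\bar z_q$ give
\[
T^*_{1,p\bar1}=\theta_p+O(1+|N^*|),\qquad T^*_{1,p\bar q}=O(1+|N^*|)\qquad(p,q\geq2).
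\]
As $T_1^*$ is traceless too, $T_1^*=\beta+O(1+|N^*|)$, where
\[
\beta=i\theta'\wedge d\bar z_1+i\,dz_1\wedge\bar\zeta,\qquad\theta'=\sum_{p\geq2}\theta_p\,dz_p,
\]
and $\zeta$ is a combination of $dz_2,\dots,dz_n$. The form $\beta$ is traceless, and
\[
\beta\wedge\bar\beta=-P\wedge(i\theta\wedge\bar\theta+i\zeta\wedge\bar\zeta).
\]
Therefore $|\beta|^2=|\theta|_P^2+|\zeta|_P^2$, whatever $\Theta$ is. We have obtained the inequality with factor $1$:
\[
|T^*|\geq|\theta|_P-C(1+|N^*|).
\]
It follows that
\[
\mathcal R^*\geq\frac{|\theta|_P^2}{2\psi}-C|\theta|_P(1+|N^*|)+\frac A2\psi-C\geq\Big(\frac A2-C\Big)\psi-C\psi|N^*|^2 .
\]
Choose first $A>2C$, and then $\tau\leq c_A$ with $c_A/\tau\geq C\sup\psi$. Neither choice involves $\tilde u$. The integrand in \eqref{eq limit} is then positive, which is a contradiction.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thrm A}]
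Consider the set of $t\in[0,1]$ for which $f=1-t+t\Phi/dV$ has a $0$-solution. It contains $t=0$, with $u=0$. It is open, and by Lemma \ref{lem zero}(1) and Proposition \ref{prop lap}(b) it is closed. This proves existence.

Let $u$ be any smooth solution of \eqref{eq main}. At a minimum point of $u$ we have $\alpha+dd^cu\in\Gamma$. Since $X$ is connected and $\Phi>0$, this holds everywhere. If $u'$ is another solution, then
\[
dd^c(u-u')\wedge(2\alpha+dd^cu+dd^cu')\wedge\Theta=0 .
\]
This linear equation for $u-u'$ is elliptic, so $u-u'$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm B}]
By G{\aa}rding's theory, $\Theta=\alpha_1\wedge\dots\wedge\alpha_{m-2}\wedge\omega^{n-m}$ is a Hodge-Riemann form, and $m$-positive forms are admissible for it \cite[Section 3.2]{Xia}. A sequentially positive product of $n-2$ forms is also a Hodge-Riemann form, with hyperbolicity cone $\Gamma$ \cite{Li}. So Theorem \ref{thrm A} gives the case of degree two.

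If $n\leq4$, the other degrees are $1$, $n-1$ and $n$. In degree $1$ the equation is linear and elliptic. In degree $n$ it is solved by Yau's theorem \cite{Yau}. In degree $n-1$ the coefficient is a single K\"ahler form, so we have an ordinary Hessian equation with an admissible background form. This is solved in \cite{DK,Sze}. Uniqueness follows as above.
\end{proof}

\subsection{Miscellaneous}\label{sec misc}

\subsubsection{The Hodge index theorem}
The quadratic equation is enough to answer the question of \cite{Xia} recalled in the introduction. Let $\alpha$ be closed and admissible, with $\int\alpha^2\wedge\Theta=1$. Let $\beta$ be a closed real $(1,1)$-form with $\int\alpha\wedge\beta\wedge\Theta=0$. For small $t>0$, Theorem \ref{thrm A} gives an admissible form $W=\alpha+t\beta+dd^cu$ with
\[
Q(W,W)=1+t^2\int\beta^2\wedge\Theta .
\]
Now $\int Q(W,\alpha)\,dV=1$, and $Q(W,\alpha)\geq Q(W,W)^{1/2}$ at every point. Hence $\int\beta^2\wedge\Theta\leq0$. Equality forces $W=\alpha$, so that $\beta$ is $dd^c$-exact. This recovers the Hodge index theorem of \cite{Xia} from a Hessian equation.

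\subsubsection{Higher degrees}
Besides the linear algebra, the degree enters in Step 3. There the ellipticity bound $|\xi|_P\geq c|\xi|/\lambda$ and the mass bound $\int\lambda\,dV=1$ are just enough to make the projections of $\mu$ small. We do not have a corresponding balance for $l\geq3$. The first case of \eqref{eq xiao} left open is $n=5$, $l=3$.

\end{document}
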